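\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\Sp}{\mathcal S}
\newcommand{\m}{\mathfrak m}
\newcommand{\f}{\mathfrak f}

\title{Sticky particle solutions to the multi-dimensional pressureless Euler equations for almost every initial velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Cauchy problem for the pressureless Euler system in dimension $d\geq2$, in the class of sticky particle solutions. Such solutions may fail to exist, and for the Baire generic data of Bianchini and Daneri they exist because no collision ever occurs.

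We prove that, for every initial density with finite second moment, a global sticky particle solution exists for almost every initial velocity of finite energy. For absolutely continuous densities we also obtain almost sure existence for the rough Gaussian velocities with power law spectrum used in cosmology. For these data collisions begin at once, and the adhesion principle does not select a solution. There are uncountably many, and both the collisionless flow and the transport-collapse approximations are weak limits of sticky particle solutions with exactly the same initial datum.
\end{abstract}

\section{Introduction}

The subject of this paper is the pressureless Euler system in $[0,\infty)\times\R^d$,
\begin{equation}\label{eq:E}
\left\{\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho u)=0,\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)=0.
\end{aligned}\right.
\end{equation}
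The initial density $\rho_0$ belongs to the space $\mathcal P_2(\R^d)$ of probability measures with finite second moment, and the initial velocity $u_0$ belongs to $L^2(\rho_0)=L^2(\rho_0;\R^d)$.

The system goes back to Zeldovich's theory of the large scale structure of the universe \cite{Zel}. In that context the initial velocity is random, a standard choice being a Gaussian gradient field with a power law spectrum \cite{VDFN}. Matter moves freely until it collides, and then moves on together, conserving momentum. Following \cite{Sev,BN}, a \emph{sticky particle solution} is a flow $X(t,y)$ with $X(0,y)=y$ such that
\begin{equation}\label{eq:flow}
\begin{gathered}
\partial_tX(t,\cdot)=\E_{\rho_0}[u_0\,|\,X(t,\cdot)]\quad\text{for a.e. }t>0,\\
X(t,y)=X(t,y')\ \Longrightarrow\ X(t',y)=X(t',y')\quad\text{for all }t'\geq t\geq0,
\end{gathered}
\end{equation}
where $y,y'$ range over a set of full measure independent of the times. Such a flow generates a distributional solution of \eqref{eq:E} with nonincreasing energy.

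On the line the theory is complete. Existence was proved in \cite{ERS,BG}, a projection formula for all data of finite energy was found in \cite{NS}, and uniqueness is shown in \cite{HW,HK}.

For $d\geq2$, global existence for all data was claimed in \cite{Sev}, but Bressan and Nguyen \cite{BN} gave counterexamples to existence and to uniqueness, with smooth density and continuous velocity. Solutions with collisions have been constructed for finitely many particles, under symmetry assumptions (see e.g.\ \cite{CHT}), and locally for analytic data \cite{BCH}. For general data, measure-valued solutions are available \cite{CSW}. Bianchini and Daneri \cite{BD} introduced the compact class of \emph{dissipative solutions}, whose trajectories may cross. They proved that a dense $G_\delta$ set of data, in the weak topology, has a unique dissipative solution. That solution is sticky because it consists of disjoint straight lines.

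This leaves the question of whether sticky particle solutions exist for a large set of data in which matter does collide; the problem of continuing solutions past collisions is recalled as open in \cite{HK}. We show that they exist for every density and almost every velocity.

\begin{theorem}\label{thm:main}
Let $d\geq2$ and $\rho_0\in\mathcal P_2(\R^d)$. There is a centered Gaussian random element $B$ of $L^2(\rho_0)$ such that, for every $w\in L^2(\rho_0)$, the datum $(\rho_0,w+B)$ almost surely has a global sticky particle solution.
\end{theorem}

Thus the velocities without a solution form a Haar null subset of $L^2(\rho_0)$, which is the usual meaning of ``measure zero'' in infinite dimension \cite{Chr,HSY}. By \cite{BN} this set can be nonempty. The noise in Theorem \ref{thm:main} is adapted to $\rho_0$. For absolutely continuous densities one can use the fields of the cosmological model.

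\begin{theorem}\label{thm:gauss}
Let $d\geq2$, let $\rho_0\in\mathcal P_2(\R^d)$ be absolutely continuous, and let $w\in L^2(\rho_0)$. Let $B:\R^d\to\R^d$ be a continuous centered Gaussian field with stationary increments, whose spectral density matrix satisfies
\begin{equation}\label{eq:spectrum}
S(k)\geq c\,|k|^{-d-2H}\,\frac{k\otimes k}{|k|^2}\qquad\text{for }|k|\geq R,
\end{equation}
for some $c,R>0$ and $H\in(0,1)$. Then almost surely the datum $(\rho_0,w+B)$ has uncountably many global sticky particle solutions.
\end{theorem}

This covers fractional Brownian fields of any index and amplitude, either potential or with independent components. Taking $H>\alpha$, we see that for a compactly supported $\rho_0\in L^1$ almost every $u_0\in C^\alpha$, $0\leq\alpha<1$, has uncountably many solutions.

Both results come from a deterministic theorem. Set $\Phi_t(y)=y+tu_0(y)$, and let $\pi_{t,x}$ be the conditional measures of $\rho_0$ on the fibers $\Phi_t^{-1}(x)$. We call $s>0$ a \emph{mixing time} if $(\Phi_s)_\#\rho_0$ is absolutely continuous and, for $(\Phi_s)_\#\rho_0$-a.e.\ $x$, the measure $\pi_{s,x}$ has no atoms and is not concentrated on a hyperplane. Hyperplanes are always affine.

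Two kinds of dissipative solutions appear in the statement. In the \emph{collisionless flow} every particle keeps its velocity, whatever it meets. In a \emph{transport-collapse approximation} (the name comes from \cite{Br}) particles move freely, except that at finitely many given times all the mass at each point takes its mean velocity.

\begin{theorem}\label{thm:baire}
Let $d\geq2$ and assume that $(\rho_0,u_0)$ has arbitrarily small mixing times. Then there is a compact convex set $\K$ of dissipative solutions with this datum such that:
\begin{enumerate}
\item the sticky particle solutions in $\K$ form a dense $G_\delta$ subset of $\K$;
\item $\K$ contains the collisionless flow and every transport-collapse approximation whose first collapse occurs at a mixing time.
\end{enumerate}
Moreover, there are uncountably many sticky particle solutions with pairwise different densities.
\end{theorem}

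For the data of Theorem \ref{thm:gauss}, almost every time is mixing. So the adhesion principle does not distinguish, in the weak topology, a dust which collapses from one whose streams pass through each other. This is in sharp contrast with the generic uniqueness of \cite{BD}.

The difficulty is that these data have no first collision, and that for $d\geq2$ an arbitrarily small deflection destroys all later collisions. We use collisions in which the incoming velocities affinely span $\R^d$. In such a collision the outgoing velocity can be steered by slightly changing the incoming masses. Together with absolute continuity, this allows us to insert new collisions at an earlier time while keeping the later ones. The new collisions condense most of the mass into finitely many particles in general position. Baire's theorem, used as in the theory of differential inclusions (see \cite{DS}), then repeats the step backward to $t=0$. Collisions accumulating at the initial time appear in \cite[Example 3]{BN}, and the general position argument is taken from \cite{BD}.

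Section \ref{sec:prel} recalls dissipative solutions. In Section \ref{sec:forests} we define $\K$, and in Section \ref{sec:approx} we prove the approximation results. Theorem \ref{thm:baire} is proved in Section \ref{sec:gdelta}, and Theorems \ref{thm:main} and \ref{thm:gauss} in Section \ref{sec:random}.

\section{Preliminaries}\label{sec:prel}

Let $\Gamma=C([0,\infty);\R^d)$ with the topology of locally uniform convergence, and give $\mathcal P(\Gamma)$ the narrow topology. We write $e_t(\gamma)=\gamma(t)$, and $\F_t$ for the $\sigma$-algebra generated by the restriction of curves to $[t,\infty)$. The total variation of a measure is denoted by $\|\cdot\|$. Until Section \ref{sec:random} the datum is fixed, with $u_0$ Borel. We set
\[
\ell_y(t)=\Phi_t(y),\qquad W_0(\gamma)=u_0(\gamma(0)).
\]

\begin{definition}[cf.\ \cite{BD}]
A measure $\eta\in\mathcal P(\Gamma)$ is a \emph{dissipative solution} if $(e_0)_\#\eta=\rho_0$, it is concentrated on locally absolutely continuous curves, and
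\[
\dot\gamma(t)=\E_\eta[W_0\,|\,\F_t]\qquad\text{for a.e. }t>0.
\]
The set of dissipative solutions is denoted by $\D$. A measure on $\Gamma$ is \emph{sticky} if it is concentrated on a Borel set $\Sigma$ in which any two curves that meet coincide from then on.
\end{definition}

We can take $\Sigma$ to be $\sigma$-compact. On $\Sigma$ the restriction of $\gamma$ to $[t,\infty)$ is then a Borel function of $\gamma(t)$. Hence a sticky $\eta$ is the law of a flow $X(\cdot,y)$, and $\F_t=\sigma(e_t)$ up to null sets. The sticky elements of $\D$ are therefore exactly the solutions of \eqref{eq:flow}.

\begin{lemma}\label{lem:linear}
Let $(e_0)_\#\eta=\rho_0$. Then $\eta\in\D$ if and only if, for all $0\leq s<t$ and all bounded $\F_t$-measurable $\phi$,
\begin{equation}\label{eq:linear}
\int\!\!\int_0^t|\dot\gamma(r)|^2\,dr\,d\eta\leq t\int|W_0|^2\,d\eta,\qquad
\int\big(\gamma(t)-\gamma(s)-(t-s)W_0\big)\phi\,d\eta=0.
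\end{equation}
The set $\D$ is convex and compact.
\end{lemma}

Here the action of a curve which is not absolutely continuous is $+\infty$.

\begin{proof}
Necessity follows from Jensen's inequality and from $\F_t\subset\F_r$ for $r<t$. Conversely, \eqref{eq:linear} gives $\E_\eta[\dot\gamma(r)-W_0|\F_t]=0$ for a.e.\ $r$ and all rational $t>r$. These $\sigma$-algebras generate $\F_r$, and $\dot\gamma(r)$ is $\F_r$-measurable, so $\eta\in\D$.

Both conditions are linear in $\eta$. The first gives tightness, and it is closed by lower semicontinuity. It suffices to impose the second for continuous $\phi$. It then passes to the limit, because $\gamma(t)-\gamma(s)$ is bounded in $L^2$ and $u_0$ is a limit in $L^1(\rho_0)$ of bounded continuous functions.
\end{proof}

For $\delta\in(0,1)$, let $H_\delta\subset\Gamma\times\Gamma$ be the closed set of pairs such that
\[
\gamma(t)=\gamma'(t),\qquad|\gamma(t')-\gamma'(t')|\geq\delta\qquad\text{for some }0\leq t\leq t'\leq1/\delta.
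\]
Let $U_\delta$ be the set of $\eta\in\mathcal P(\Gamma)$ for which there is a Borel set $K$ with $\eta(K)>1-\delta$ and $(K\times K)\cap H_\delta=\emptyset$.

\begin{lemma}\label{lem:gdelta}
The sets $U_\delta$ are open, and $\bigcap_nU_{2^{-n}}$ is the set of sticky probability measures.
\end{lemma}

\begin{proof}
By inner regularity $K$ can be taken compact. It then has an open neighborhood $O$ with $(O\times O)\cap H_\delta=\emptyset$, and $\eta(O)>1-\delta$ is an open condition. A sticky measure clearly lies in every $U_\delta$. Conversely, let $K_n$ be the set corresponding to $\delta=2^{-n}$. By the Borel--Cantelli lemma, $\Sigma=\liminf_nK_n$ has full measure. Two curves of $\Sigma$ lie in $K_n$ for all large $n$, so they cannot meet and later separate.
\end{proof}

\section{Dissipative solutions with spanning collisions}\label{sec:forests}

In this section we define $\K$ by superposing finite particle systems, and show that it contains the transport-collapse approximations. A family of vectors, or a measure on $\R^d$, is said to \emph{span} if it is not carried by a hyperplane.

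\subsection{Definition of trees and forests}

\begin{definition}[Trees]
A \emph{tree} with collision times $0<t_1<\dots<t_N$ is a finite system of particles with positive masses of sum one, evolving as follows. The initial particles, called \emph{leaves}, move along lines $\ell_y$ until $t_1$. At each time $t_j$ the particles are divided into \emph{groups}, the members of a group being at the same point. Each group is replaced by one particle with the same mass and momentum, which moves freely until the next collision time. We require that
\begin{enumerate}
\item in every group at time $t_1$ the velocities span;
\item only one particle is left after $t_N$.
\end{enumerate}
\end{definition}

At later times a group may have a single member. Particles are allowed to meet without being in the same group. There are countably many combinatorial types. A tree of a given type is determined by the masses, initial positions and velocities of its leaves, and we regard it as a point of a Euclidean space.

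A tree $\omega$ defines $\eta_\omega=\sum_im_i\delta_{\gamma_i}\in\mathcal P(\Gamma)$, where $m_i$ is the mass of the $i$-th leaf and $\gamma_i$ its whole trajectory. Since collisions conserve momentum and do not increase the energy, $\eta_\omega$ satisfies \eqref{eq:linear}.

\begin{definition}[Forests]
A \emph{forest} is a finite Borel measure $\m$ on the trees with given collision times. We set $\eta_\m=\int\eta_\omega\,d\m(\omega)$ and call $\rho_\m=(e_0)_\#\eta_\m$ the \emph{load} of $\m$. The forest is \emph{admissible} if $\rho_\m\leq\rho_0$. In this case we let the unused mass move freely, and set
\[
[\m]=\eta_\m+\ell_\#(\rho_0-\rho_\m),\qquad\text{where }\ell:y\mapsto\ell_y.
\]
\end{definition}

By Lemma \ref{lem:linear}, $[\m]\in\D$. Let $\Sp_s$ be the set of all $[\m]$ with first collision time $s$, and define
\[
\Sp=\bigcup_{s\text{ mixing}}\Sp_s,\qquad\K=\overline{\Sp}\subset\D.
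\]
The choice $\m=0$ gives the collisionless flow. Each $\Sp_s$ is convex, since later collision times can be added by using groups with one member.

By \emph{discarding} mass $\eps$ we mean replacing $\m$ by some $\m'\leq\m$ with $\|\m-\m'\|\leq\eps$. This changes $[\m]$ by at most $2\eps$ in total variation. By inner regularity, after discarding an arbitrarily small mass a forest becomes \emph{compact}, that is, concentrated on a compact set of trees of finitely many types.

\subsection{Steering of spanning collisions}

Let $v_1,\dots,v_n$ have weights $p_i>0$ of sum one, mean $\bar v$ and covariance matrix $C$. If $v-\bar v$ is in the range of $C$, the weights
\begin{equation}\label{eq:weights}
p_i'=p_i\big(1+\langle C^{-1}(v-\bar v),v_i-\bar v\rangle\big)
\end{equation}
have sum one and give the mean $v$. When the $v_i$ span, $C$ is invertible, and this is an open condition. The continuity of \eqref{eq:weights} therefore gives the following.

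\begin{lemma}\label{lem:steer}
Given a compact family of spanning groups and $\eps\in(0,1)$, there is $\theta>0$ with the following property. If the incoming velocities of a group are changed by at most $\theta$, they still span. Moreover, any total mass and outgoing velocity within $\theta$ of the original ones can then be obtained by multiplying the incoming masses by factors in $[1-\eps,1+\eps]$, which depend continuously on the data.
\end{lemma}

\subsection{Discrete in time solutions}

\begin{proposition}\label{prop:discrete}
Let $\eta\in\D$ be concentrated on curves which are affine on each interval determined by $0=t_0<t_1<\dots<t_N$, including $[t_N,\infty)$. Assume that $t_1$ is mixing and that the conditional law of $W_0$ given $\F_{t_1}$ spans almost surely. Then $\eta\in\K$.
\end{proposition}

\begin{proof}
The velocity on the interval starting at $t_j$ is $\E_\eta[W_0|\F_{t_j}]$, and it equals $W_0$ for $j=0$. We generate a random tree backward in time. First draw a trajectory on $[t_N,\infty)$ from its law under $\eta$. Given a particle whose trajectory on $[t_j,\infty)$ has been drawn, draw $n_j$ independent continuations to $[t_{j-1},t_j]$ from the conditional law given $\F_{t_j}$. These form a group at time $t_j$. Their velocities $v_i$ are independent, identically distributed and square integrable, and their expectation is the outgoing velocity $v$.

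Apply \eqref{eq:weights} with $p_i=1/n_j$. As $n_j\to\infty$, the matrix $C$ converges to the covariance of the law, which is invertible on the space parallel to its affine hull. Moreover, $|v-\bar v|=O(n_j^{-1/2})$ and $\max_i|v_i|=o(n_j^{1/2})$ in probability. Hence, with probability tending to one, $|n_jp_i'-1|\leq\eps$ for all $i$, and for $j=1$ the $v_i$ span.

Choose $n_N,\dots,n_1$, in this order, so large that this happens for all groups with probability at least $1-\eps$. On this event the mass fractions $p_i'$ define a tree. Let $\m$ be $(1+\eps)^{-N}$ times its law, restricted to the event. Before the restriction each leaf trajectory has law $\eta$, and on the event each leaf has mass at most $(1+\eps)^N/(n_1\cdots n_N)$. Therefore $\eta_\m\leq\eta$. So $\m$ is admissible, and $[\m]\to\eta$ as $\eps\to0$ because $\|\m\|\to1$.
\end{proof}

This applies to a transport-collapse approximation with $t_1$ mixing. Indeed, in that case $\F_{t_1}=\sigma(e_{t_1})$, and the conditional law of $W_0$ is the image of $\pi_{t_1,x}$ under $y\mapsto(x-y)/t_1$.

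\section{Approximations of dissipative solutions}\label{sec:approx}

From now until the end of Section \ref{sec:gdelta} we assume that $d\geq2$ and that there are arbitrarily small mixing times. We approximate the elements of $\Sp$ in three ways. First we move the first collision to an earlier time. Then we turn most of the mass into a finite sticky system after a short time. Finally we arrange that nearby initial positions have nearby trajectories. The first and third steps rest on two general constructions, which we describe first.

\begin{lemma}[Small deflections]\label{lem:kick}
Let $s'$ be a mixing time, let $\rho_c$ be finitely many measures with $\sum_c\rho_c\leq\rho_0$, and let $\theta,\kappa>0$. There are forests $\f_c$, with $s'$ as their only collision time, such that:
\begin{enumerate}
\item $\sum_c\rho_{\f_c}\leq\sum_c\rho_c+\kappa\rho_0$ and $\|\f_c\|\geq\|\rho_c\|-\kappa$;
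\item each tree has a main leaf $\ell_y$ of mass at least $1-\kappa$, its outgoing velocity is within $\theta$ of $u_0(y)$, and the law of $y$ under $\f_c$ is at most $\rho_c$.
\end{enumerate}
Given a mixing time $s>s'$, we can also require that the law under $\f_c$ of the position at time $s$ be within $\kappa$ of $(\Phi_s)_\#\rho_c$ in total variation.
\end{lemma}

\begin{proof}
Let $y$ be distributed according to $\rho_c$, and draw $y_1,\dots,y_n$ independently from $\pi_{s',x}$, where $x=\Phi_{s'}(y)$. The lines $\ell_{y_i}$ pass through $x$ at time $s'$, with velocities $u_0(y_i)=(x-y_i)/s'$. Fix $n$ so large that these velocities span outside an event of measure less than $\kappa/2$, and remove that event.

Let $b$ be the first vector, in a fixed enumeration of $\mathbb Q^d$, such that $u_0(y)+b$ is interior to the convex hull of the $u_0(y_i)$. Write $u_0(y)+b=\sum_i\alpha_iu_0(y_i)$ with $\alpha_i>0$ of sum one; for measurability, take the weights which maximize $\prod_i\alpha_i$. For $0<\lambda<\min\{1,\kappa/n\}$, merge at time $s'$ the leaf $\ell_y$, with mass $1-\lambda$, and the leaves $\ell_{y_i}$, with masses $\lambda\alpha_i$. This is a tree, with outgoing line
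\[
t\mapsto\ell_y(t)+\lambda(t-s')b.
\]
Let $\f_c$ be its law, restricted to $\{\lambda|b|\leq\theta\}$. For each $i$, the sum over $c$ of the laws of $y_i$ is at most $\rho_0$. So (1) and (2) hold for small $\lambda$.

Let $\sigma_c^b$ be the law of $\Phi_s(y)$ on the event that the vector $b$ is chosen. It is absolutely continuous and does not depend on $\lambda$. The position at time $s$ is distributed as the sum, over $\lambda|b|\leq\theta$, of the translates of $\sigma_c^b$ by $\lambda(s-s')b$. Translations are continuous in $L^1$, so as $\lambda\to0$ this sum tends to $\sum_b\sigma_c^b$ in total variation. The last assertion follows.
\end{proof}

\begin{corollary}\label{cor:full}
If $s$ is mixing, every element of $\Sp_s$ is a limit of solutions $[\m_n]\in\Sp_s$ with $\m_n$ compact and $\|\m_n\|\to1$.
\end{corollary}

\begin{proof}
Given $\m$, apply Lemma \ref{lem:kick} at time $s$ to the single measure $\rho_0-\rho_\m$. The forest $(\m+\f)/(1+\kappa)$ is admissible. As $\theta,\kappa\to0$ its mass tends to one and the associated solution tends to $[\m]$. Finally discard a small mass to make it compact.
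\end{proof}

The second construction changes what arrives at the first collision without changing what leaves it. Let $\m$ be a compact admissible forest with first collision time $s$. Given $\theta>0$, split it into finitely many pieces, each carried by a set of trees of one type and of diameter at most $\theta$. Choose a reference tree in each of these sets. A \emph{slot} $c$ is a piece together with the index of a leaf. We denote by $\gamma_c$ the trajectory of that leaf in the reference tree, and by $\rho_c$ the contribution of the slot to the load. Thus $\sum_c\rho_c=\rho_\m$. We set $\sigma_c=(\Phi_s)_\#\rho_c$.

By a \emph{supply} we mean a family $(\f_c)$, indexed by the slots, of one of two kinds: either finite measures on the lines $\ell_y$, or forests whose only collision time is the same $s'<s$. In both cases the elements have an outgoing line, and the load is the distribution of initial mass.

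\begin{lemma}[Substitution]\label{lem:subst}
Let $\eps\in(0,1)$. Choose $\theta$ small enough, and then $\kappa$ small enough. Let $(\f_c)$ be a supply such that:
\begin{enumerate}
\item the sum of the loads is at most $\rho_0$;
\item the outgoing velocities in $\f_c$ are within $2\theta$ of $\dot\gamma_c(0)$;
\item the law $\tilde\sigma_c$ under $\f_c$ of the position at time $s$ satisfies $\|\tilde\sigma_c-\sigma_c\|\leq\kappa$.
\end{enumerate}
Then one obtains an admissible forest from $\m$ by discarding mass $2\eps$, replacing each leaf in slot $c$ by an element of $\f_c$ with the same position at time $s$, and multiplying its mass by a factor in $[1-\eps,1+\eps]$. The trees are unchanged after time $s$, and their groups at time $s$ still span.
\end{lemma}

\begin{proof}
Write $\sigma_c\wedge\tilde\sigma_c=h_c\sigma_c$ with $0\leq h_c\leq1$, so that $\int(1-h_c)\,d\sigma_c\leq\kappa$. For a tree $\omega$ and a slot $c$ of its piece, let $x_c(\omega)$ be the position of the corresponding leaf at time $s$. Multiply $\m$ by $\prod_ch_c(x_c(\omega))$, the product being over these slots. The masses of the leaves are bounded below by some $m_*>0$. Hence the mass lost is at most $\kappa/m_*$ times the number of slots, which is less than $\eps$ for small $\kappa$.

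Disintegrate $\f_c=\int\f_{c,x}\,d\tilde\sigma_c(x)$ with respect to the position at time $s$. Replace the leaves of $\omega$, independently, by elements drawn from the measures $\f_{c,x_c(\omega)}$. The members of each group still meet at time $s$, and their velocities have changed by at most $3\theta$. If $\theta$ is small, Lemma \ref{lem:steer} gives factors in $[1-\eps,1+\eps]$ which restore the mass and momentum of each group.

Finally, divide the resulting forest by $1+\eps$. The elements placed in slot $c$, counted with their masses, then have distribution at most
\[
\int\f_{c,x}\,h_c(x)\,d\sigma_c(x)\leq\f_c.
\]
By (1) the new forest is admissible.
\end{proof}

\subsection{Moving the first collision backward}

\begin{proposition}\label{prop:back}
Let $s'<s$ be mixing times. Every element of $\Sp_s$ is a limit of solutions $[\m_n]\in\Sp_{s'}$ such that $\|\m_n\|\to1$, the first two collision times are $s'$ and $s$, and all groups at both times span.
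\end{proposition}

\begin{proof}
By Corollary \ref{cor:full} we may start from a compact forest $\m$ with mass close to one. Apply Lemma \ref{lem:kick} to the measures $\rho_c$ of its slots, with $\kappa/2$ in place of $\kappa$. Dividing the forests $\f_c$ by $1+\kappa/2$, we obtain a supply to which Lemma \ref{lem:subst} applies.

The trajectory of each new main leaf coincides after time $s$ with that of the leaf it replaces. Before time $s$ their velocities differ by at most $3\theta$, so their distance is at most $3\theta s$. The other new leaves carry a fraction at most $\kappa$ of the mass. Since $1-\|\m\|$, $\eps$, $\theta$ and $\kappa$ are arbitrarily small, the assertion follows.
\end{proof}

\subsection{Finite sticky particle approximation}

\begin{proposition}\label{prop:finite}
Let $\tau>0$. Every element of $\Sp$ is a limit of solutions $[\m_n]\in\Sp$ with $\|\m_n\|\to1$ and the following property. On $[\tau,\infty)$, $\eta_{\m_n}$-almost every curve follows one of finitely many trajectories, and any two of these which meet coincide from then on.
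\end{proposition}

\begin{proof}
Applying Proposition \ref{prop:back} twice and discarding a small mass, we may start from a compact forest $\m$ with mass close to one, whose first two collision times are $s'<s<\tau$, and whose groups span at both times. Split it into pieces of diameter at most $\theta$, as above. Consider the parts after time $s$ of the finitely many reference trees. Their initial particles are those formed at time $s$.

We first put this finite system in general position. Keep its masses, groups and collision times fixed. The possible positions and velocities then form a finite-dimensional vector space $Z$. Consider two initial particles, and let $\Delta(t)$ be the difference of their positions.

If they belong to different trees, translate one tree by $\zeta\in\R^d$. The particles meet only if $\zeta$ lies on the curve $-\Delta([s,\infty))$. If they belong to the same tree, they are joined at some time $t_j>s$, as parts of two different members of a group, with masses $M$ and $M'$. For $t\leq t_j$, add $(t_j-t)\zeta/M$ to all trajectories leading to the first member, and subtract $(t_j-t)\zeta/M'$ from those leading to the second. This is a translation in $Z$. The two particles meet before $t_j$ only if
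\[
\Big(\frac1M+\frac1{M'}\Big)\zeta=-\frac{\Delta(t)}{t_j-t}\qquad\text{for some }t\in[s,t_j).
\]
In both cases the bad $\zeta$ lie on a locally Lipschitz curve, which is negligible because $d\geq2$. By Fubini's theorem, for almost every point of $Z$ particles meet only where they are joined. Choose such a system within $\theta$ of the reference one, and call it the model.

Now modify each tree of $\m$ so that after time $s$ it follows the model of its piece. Keep the lines of the leaves, and hence the collision points at time $s'$. Give each particle formed at time $s'$ the velocity which takes it to the model position of its group at time $s$. By Lemma \ref{lem:steer}, choose the masses of these particles so that each group at time $s$ has the mass and outgoing velocity of the model. By the same lemma, choose the masses of the leaves so that each group at time $s'$ produces the required mass and velocity.

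As $\theta\to0$ all these changes tend to zero uniformly. For small $\theta$ the masses of the leaves thus grow at most by a factor $1+\eps$. After division by $1+\eps$ the modified forest is admissible, and it has the required properties.
\end{proof}

\subsection{Separation of the initial positions}

Let $V_\delta$ be the set of $\eta\in\D$ for which there are finitely many open sets $O_c\subset\R^d$, at positive mutual distance, and curves $\gamma_c$, such that
\begin{equation}\label{eq:V}
\eta\Big(\bigcup_c\Big\{\gamma:\ \gamma(0)\in O_c,\ \sup_{[0,1/\delta]}|\gamma-\gamma_c|<\delta/2\Big\}\Big)>1-\delta/2.
\end{equation}
The next proof is a purification argument in the spirit of \cite{DWW}.

\begin{proposition}\label{prop:separate}
For every $\delta\in(0,1)$, the set $\Sp\cap V_\delta$ is dense in $\Sp$.
\end{proposition}

\begin{proof}
Start again from a compact forest $\m$ with mass close to one, whose first collision time $s$ is mixing. Fix $\eps$, $\theta$, the slots and $\kappa$ as in Lemma \ref{lem:subst}. Write $\rho_c=g_c\rho_0$, where $\sum_cg_c\leq1$ and $g_c(y)=0$ if $|u_0(y)-\dot\gamma_c(0)|>\theta$.

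Partition $\R^d$ into small dyadic cubes $Q$ and choose independent uniform variables $\zeta_Q\in[0,1]$. Order the slots, and define disjoint random sets
\[
E_c=\bigcup_Q\Big\{y\in Q:\ \sum_{c'<c}g_{c'}(y)\leq\zeta_Q<\sum_{c'\leq c}g_{c'}(y)\Big\}.
\]
With respect to $(\Phi_s)_\#\rho_0$, the measure $(\Phi_s)_\#(\rho_0|_{E_c})$ has density $\pi_{s,x}(E_c)$. Its expectation is $\int g_c\,d\pi_{s,x}$, the density of $\sigma_c$. Its variance is at most $\sum_Q\pi_{s,x}(Q)^2$, which tends to zero with the size of the cubes because $\pi_{s,x}$ has no atoms. By dominated convergence, there are a partition and a realization such that
\[
\|(\Phi_s)_\#(\rho_0|_{E_c})-\sigma_c\|\leq\kappa\qquad\text{for all }c.
\]

Apply Lemma \ref{lem:subst} with $\f_c=\ell_\#(\rho_0|_{E_c})$. As in Proposition \ref{prop:back}, the new solution is close to $[\m]$. The trajectories in slot $c$ now start in $E_c$, and for small $\theta$ they stay within $\delta/4$ of $\gamma_c$ on $[0,1/\delta]$. Choose compact subsets of the $E_c$ which miss an arbitrarily small amount of $\rho_0$-mass, and let $O_c$ be small neighborhoods of them. Then \eqref{eq:V} holds, provided $1-\|\m\|$ and $\eps$ are small.
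\end{proof}

\section{A dense $G_\delta$ set of sticky particle solutions}\label{sec:gdelta}

Theorem \ref{thm:baire} follows from the next lemma, whose proof is given afterwards.

\begin{lemma}\label{lem:dense}
For every $\delta\in(0,1)$, the set $\Sp\cap U_\delta$ is dense in $\K$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:baire}]
The set $\K$ is compact by Lemma \ref{lem:linear}. By Proposition \ref{prop:back}, the convex sets $\overline{\Sp_s}$ increase as the mixing time $s$ decreases, so $\K$ is convex. Assertion (2) was proved in Section \ref{sec:forests}. Assertion (1) follows from Lemmas \ref{lem:gdelta} and \ref{lem:dense} and from Baire's theorem.

Fix a mixing time $s$ and $t>s$. A single collapse at time $s$ replaces $\Phi_t$ by $\E_{\rho_0}[\Phi_t|\Phi_s]$, which has a strictly smaller second moment. So the continuous affine map $\eta\mapsto(e_t)_\#\eta$ is not constant on the convex set $\K$. Its level sets are therefore closed and have empty interior in $\K$. Countably many of them cannot cover a dense $G_\delta$ set, which proves the last assertion.
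\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dense}]
By Proposition \ref{prop:separate}, it suffices to approximate $\eta\in\Sp\cap V_\delta$. Let $r>0$ be a lower bound for the distances between the sets $O_c$. Let $G$ be the set of curves which belong to the union in \eqref{eq:V} and satisfy $\sup_{[0,\tau]}|\gamma-\gamma(0)|<r/2$. This set is open, and $\eta(G)>1-\delta/2$ if $\tau$ is small.

Take the solutions $[\m_n]\to\eta$ of Proposition \ref{prop:finite}. Let $K_n$ be the set of curves in $G$ which follow one of the finitely many trajectories of $\m_n$ on $[\tau,\infty)$. For large $n$ we have $[\m_n](G)>1-\delta/2$ and $\|\m_n\|>1-\delta/2$, so $[\m_n](K_n)>1-\delta$.

Suppose that two curves of $K_n$ meet at time $t$. If $t\geq\tau$, they coincide from then on. If $t<\tau$, they start in the same $O_c$, so their distance is less than $\delta$ on the whole of $[0,1/\delta]$. In neither case is the pair in $H_\delta$. Hence $[\m_n]\in U_\delta$.
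\end{proof}

\section{Almost every initial velocity}\label{sec:random}

We now prove Theorems \ref{thm:main} and \ref{thm:gauss}. We need three lemmas. The first two produce mixing times, and the third deals with densities carried by a proper affine subspace.

\begin{lemma}\label{lem:gauss}
In the setting of Theorem \ref{thm:gauss}, every fixed $s>0$ is almost surely a mixing time for $(\rho_0,w+B)$.
\end{lemma}

\begin{lemma}\label{lem:probe}
Let $\rho_0\in\mathcal P_2(\R^d)$ have no atoms. There is a centered Gaussian element $B$ of $L^2(\rho_0)$ such that, for all $w\in L^2(\rho_0)$ and $s>0$, the following holds almost surely for $u_0=w+B$. The measure $(\Phi_s)_\#\rho_0$ is absolutely continuous, and almost every $\pi_{s,x}$ has no atoms and has the same support as $\rho_0$.
\end{lemma}

\begin{lemma}\label{lem:fibers}
Let $\rho_0$ be concentrated on $\R^k\times\{0\}$, with $1\leq k<d$. Write $u_0=(u',u'')\in\R^k\times\R^{d-k}$, and let $\rho_0=\int\rho^z\,dP(z)$ be the disintegration with respect to $u''$. If $(\rho^z,u')$ has a sticky particle solution in $\R^k$ for $P$-a.e.\ $z$, then $(\rho_0,u_0)$ has one in $\R^d$.
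\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
By Lemma \ref{lem:gauss}, almost surely all the times $1/n$ are mixing. Apply Theorem \ref{thm:baire}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume first that $\rho_0$ has no atoms, and take $B$ from Lemma \ref{lem:probe}. Almost surely its conclusion holds for all $s=1/n$. After an isometry, the affine hull of the support of $\rho_0$ is $\R^k\times\{0\}$ with $k\geq1$.

If $k=d$, the times $1/n$ are mixing and Theorem \ref{thm:baire} applies.

If $2\leq k<d$, we have $\Phi_s(y)=(y+su'(y),su''(y))$. By Fubini's theorem, for $P$-a.e.\ $z$ the image of $\rho^z$ under $y\mapsto y+su'(y)$ is absolutely continuous in $\R^k$. The corresponding conditional measures are $\pi_{s,(x,sz)}$, which have no atoms and span $\R^k$. So Theorem \ref{thm:baire} applies in dimension $k$ to almost every fiber, and we conclude by Lemma \ref{lem:fibers}.

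If $k=1$, we combine Lemma \ref{lem:fibers} with the one-dimensional theorem: every datum with $\rho\in\mathcal P_2(\R)$ and $u\in L^2(\rho)$ has a solution of \eqref{eq:flow}. See \cite{NS}, and \cite[Section 4]{HK} for this formulation.

For general $\rho_0$, define $B$ as above on the nonatomic part, if there is one. On the atoms $y_j$, let its values be standard Gaussian vectors, independent of each other and of the rest. Condition on the nonatomic part of $B$, and fix a sticky solution for that part of the datum. If $\gamma$ is locally absolutely continuous and $\gamma(0)\neq y_j$, the line $y_j+tv$ meets $\gamma$ only if $v=(\gamma(t)-y_j)/t$ for some $t>0$. These $v$ form a Lebesgue null set, since $d\geq2$. Thus, almost surely, the lines of the atoms are pairwise disjoint and meet only a null set of the other trajectories. Adding them gives a sticky solution for the whole datum.

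It remains to justify the conditioning. As in Lemma \ref{lem:linear}, the pairs $(u_0,\eta)$ with $\eta$ dissipative form a closed subset of $L^2(\rho_0)\times\mathcal P(\Gamma)$. By Lemma \ref{lem:gdelta}, the velocities with a sticky solution form an analytic set. This set is universally measurable, so Fubini's theorem applies.
\end{proof}

We turn to the lemmas. The first uses the classical moment method for occupation densities \cite{GH}.

\begin{proof}[Proof of Lemma \ref{lem:gauss}]
The measure $\rho_0$ is a countable sum of measures with bounded, compactly supported densities. The conditional measures of a sum are convex combinations of those of its terms, so it suffices to treat one such measure.

By \eqref{eq:spectrum}, if $\sum_ja_j=0$ then
\[
\operatorname{Var}\Big(\sum_ja_j\cdot B(y_j)\Big)\geq c\int_{|k|\geq R}\Big|\sum_j(k\cdot a_j)e^{ik\cdot y_j}\Big|^2\frac{dk}{|k|^{d+2+2H}}.
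\]
For distinct points the right-hand side vanishes only if all $a_j$ do, by the linear independence of exponential polynomials. Hence the Gaussian vector $(\Phi_s(y_i)-\Phi_s(y_0))_{1\leq i\leq r}$ has a density, whose maximum $p_r(y_0,\dots,y_r)$ is locally bounded on the set of distinct points. This maximum does not depend on $w$. Rescaling $k$ gives $p_1(y,y')\leq C|y-y'|^{-Hd}$ on the support of $\rho_0$, so $p_1\in L^1(\rho_0\otimes\rho_0)$.

Let $\chi_\eps$ be the normalized indicator function of the ball of radius $\eps$, and set $f^A_\eps=\chi_\eps*(\Phi_s)_\#(\rho_0|_A)$. As a function of the differences $z_i-z_0$, the quantity $\int\prod_{i=0}^r\chi_\eps(x-z_i)\,dx$ has integral one. Therefore
\begin{equation}\label{eq:moment}
\E\int\prod_{i=0}^rf_\eps^{A_i}(x)\,dx\leq\int_{A_0\times\dots\times A_r}p_r\,d\rho_0^{\otimes(r+1)}.
\end{equation}
Taking $r=1$ and $A_0=A_1=\R^d$, we find that almost surely $f_\eps^{\R^d}$ is bounded in $L^2$ along a sequence $\eps\to0$. So $(\Phi_s)_\#\rho_0$ has a density $f$, and $f^A_\eps(x)\to\pi_{s,x}(A)f(x)$ for a.e.\ $x$. Define
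\[
M_r=\E\int\pi_{s,x}^{\otimes(r+1)}f(x)^{r+1}\,dx.
\]
By Fatou's lemma, $M_r(A_0\times\dots\times A_r)$ is bounded by the right-hand side of \eqref{eq:moment}. A monotone class argument gives $M_1\leq p_1\rho_0^{\otimes2}$, and also $M_d\leq p_d\rho_0^{\otimes(d+1)}$ on every product of disjoint compact sets.

The first inequality shows that the diagonal is $M_1$-null, so almost every $\pi_{s,x}$ has no atoms. By the second, the affinely dependent $(d+1)$-tuples of distinct points are $M_d$-null. So almost every $\pi_{s,x}$ spans.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:probe}]
For $n\geq1$, let $\mathcal Q_n$ be a Borel partition of $\R^d$ into $N_n=2^{8^n}$ sets of equal $\rho_0$-measure. Let $B_n$ be constant on each of these sets, all the values being independent centered Gaussian vectors with covariance $3\cdot4^{-n}\mathrm{Id}$. The series $B=\sum_nB_n$ converges almost surely in $L^2(\rho_0)$. Set
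\[
Z_n(y)=y/s+w(y)+B_1(y)+\dots+B_n(y),\qquad Z=\lim_nZ_n=\Phi_s/s.
\]
Let $g_n$ be the centered Gaussian density with covariance $4^{-n}\mathrm{Id}$, so that $g_n\leq2^{nd}$. For a Borel set $A$, define
\[
f_n^A(x)=\int_Ag_n(x-Z_n(y))\,d\rho_0(y).
\]
For each $x$ this is a martingale in $n$. Given $B_1,\dots,B_{n-1}$, the contributions of the sets $Q\in\mathcal Q_n$ are independent and bounded by $2^{nd}\rho_0(A\cap Q)$. Hence $f_n^A(x)$ converges to a limit $f^A(x)$, and
\begin{equation}\label{eq:mart}
\E|f^A(x)-f_n^A(x)|^2\leq\rho_0(A)\,\eps_n^2,\qquad\eps_n:=\Big(\sum_{m>n}\frac{4^{md}}{N_m}\Big)^{1/2}\leq Ce^{-8^n}.
\end{equation}
Almost surely $f_n^A\to f^A$ in $L^2_{\rm loc}$, while $f_n^A\,dx\to Z_\#(\rho_0|_A)$ narrowly. So this measure has density $f^A$. With $f=f^{\R^d}$, we have $\pi_{s,sx}(A)=f^A(x)/f(x)$.

By \eqref{eq:mart},
\[
\E\sum_{Q\in\mathcal Q_n}f^Q(x)^2\leq2\cdot4^{nd}/N_n+2\eps_n^2,
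\]
which is summable in $n$. Thus almost surely, for a.e.\ $x$ with $f(x)>0$, we have $\max_{Q\in\mathcal Q_n}\pi_{s,sx}(Q)\to0$. So these measures have no atoms.

Now let $\rho_0(A)>0$. Almost surely $Z_n$ is bounded in $L^2(\rho_0)$, so there is $L$ such that $|Z_n|\leq L$ on at least half of the mass of $A$, for every $n$. It follows that
\[
f_n^A(x)\geq c\,\rho_0(A)\exp\big(-4^n(|x|+L)^2\big).
\]
On the other hand, \eqref{eq:mart} and the Borel--Cantelli lemma show that almost surely, for a.e.\ $x$, we have $|f^A(x)-f_n^A(x)|\leq2^n\eps_n$ for large $n$. This is eventually smaller than the lower bound, so $f^A(x)>0$. Letting $A$ range over a countable base of open sets gives the assertion on the supports.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fibers}]
Consider the triples $(z,\eta,(K_n)_n)$, where $\eta$ is a dissipative solution for $(\rho^z,u')$ and the $K_n$ are compact sets of curves in $\R^k$ with
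\[
\eta(K_n)>1-2^{-n},\qquad(K_n\times K_n)\cap H_{2^{-n}}=\emptyset.
\]
They form a Borel set, since \eqref{eq:linear} reduces to countably many conditions. By assumption, its section over $P$-a.e.\ $z$ is nonempty. The Jankov--von Neumann theorem \cite[Theorem 18.1]{Kec} gives a selection $z\mapsto(\eta^z,(K_n^z)_n)$, which is Borel outside a $P$-null set.

Let $\eta$ be the law of $t\mapsto(\gamma(t),tz)$ under $d\eta^z(\gamma)\,dP(z)$. It satisfies \eqref{eq:linear} by linearity. It is concentrated on the Borel set of such curves with $\gamma\in\liminf_nK_n^z$ and $u''(\gamma(0))=z$. Two curves of this set which meet, at a positive time or at time zero, have the same $z$. They therefore coincide from then on.
\end{proof}

\begin{remark}
The generic solutions of Theorem \ref{thm:baire} are very different from the sheets studied in \cite{BCH}. For each $n$, consider the following condition: there are $M$ curves and $r>0$, with $Mr^{1/n}<2^{-n}$, such that mass more than $1-2^{-n}$ stays at distance less than $r$ from one of them on $[1/n,n]$. It is open, and it is dense in $\K$ by Proposition \ref{prop:finite}. Hence for a generic element of $\K$ the density is concentrated, at every positive time, on a set of Hausdorff dimension zero. This condensation can cost arbitrarily little energy on a bounded time interval, since the collisionless flow belongs to $\K$ and the action is lower semicontinuous.
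\end{remark}

\begin{remark}
Our results have two limitations. Lipschitz velocities have no small mixing times, so Theorem \ref{thm:baire} says nothing about them. Also, we do not know whether $\K=\D$, that is, whether for these data every dissipative solution is a limit of sticky particle solutions with the same datum.
\end{remark}

\end{document}
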